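\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{RIGIDITY OF STOCHASTIC ENDOMORPHISMS ON $\PP^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stable family, rigidity, absolutely continuous invariant measure, Latt\`es map.}
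\subjclass[2020]{37F80, 37F46, 32H50.}

\begin{document}
\maketitle

\begin{abstract}
Call a holomorphic endomorphism of $\PP^k$ stochastic if its small Julia set $J_k$ carries an absolutely continuous ergodic invariant probability measure with positive Lyapunov exponents. We prove that: 1. A stable holomorphic family containing a stochastic map consists either of mutually conjugate maps or of Latt\`es maps. 2. An endomorphism with $J_k=\PP^k$ preserves no foliation. The first statement extends to every dimension a rigidity theorem which, on the Riemann sphere, is proved with invariant line fields.

It follows that every stochastic map lies in the bifurcation locus, and that a stochastic map which is not Latt\`es has no non-trivial holomorphic deformation along which the topological dynamics is constant.
\end{abstract}

\section{Introduction}

\subsection{Background}
Let $\cH_d$ be the space of holomorphic endomorphisms of $\PP^k$ of degree $d\geq2$. For $f\in\cH_d$, let $T$ be the Green current and $\mu=T^k$ the measure of maximal entropy. The {\em small Julia set} $J_k$ is the support of $\mu$. We refer to \cite{DS} for the general theory. The map $f$ is a {\em Latt\`es map} if it is the quotient of an affine map of a complex torus by a finite group.

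Let $(f_\lambda)_{\lambda\in M}$ be a holomorphic family in $\cH_d$, parametrized by a connected complex manifold. It is {\em stable} if, locally in $M$, all repelling cycles contained in $J_k$ move holomorphically as repelling cycles contained in $J_k$. This notion is due to Berteloot, Bianchi and Dupont \cite{BBD}. They showed that in a stable family the sum $L(\lambda)$ of the Lyapunov exponents of $\mu$ is pluriharmonic, and that the converse holds for open subsets of $\cH_d$. See Bianchi-Ji-Xie \cite{BJX} for arbitrary families. The {\em bifurcation locus} is the complement of the largest stable open subset of $\cH_d$.

\medskip
A basic problem is to decide which maps can be deformed in a stable way. When $k=1$ and the Julia set is the sphere, a non-trivial stable deformation produces an invariant line field, by Ma\~n\'e-Sad-Sullivan \cite{MSS}. If a set of positive area of orbits is expanded to a definite scale, such a line field can exist only for a Latt\`es map; see McMullen \cite{McM} and Ha\"issinsky \cite{Hai}. So expansion on a set of positive area implies rigidity.

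This argument relies on the $\lambda$-lemma, on the differentiability of quasiconformal maps and on Koebe's theorem. None of them is available when $k\geq2$. The following results are known in higher dimension.

\medskip
1. Latt\`es maps belong to the bifurcation locus of $\cH_d$ (\cite{BBD}, Berteloot-Bianchi \cite{BB}). This uses the fact that they minimize $L$.

\medskip
2. The bifurcation locus has non-empty interior (Dujardin \cite{Duj}, Taflin \cite{Taf}).

\medskip
3. Stable {\em algebraic} families and post-critically finite maps have been studied by means of heights (Gauthier-Vigny \cite{GV}, Gauthier-Taflin-Vigny \cite{GTV}). These methods use an algebraic parameter space.

\medskip
To our knowledge, it was not known for any $k\geq2$ whether expansion on a set of positive volume implies rigidity. We show that it does when the expansion is given by an invariant measure.

\subsection{Stochastic maps}
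We denote by $\vol$ the Fubini-Study volume.

\begin{definition}
An endomorphism $f$ is stochastic if it has an ergodic invariant probability measure $m$ such that $m\ll\vol$, $m(J_k)=1$, and all Lyapunov exponents of $m$ are positive.
\end{definition}

Nothing is assumed about the critical orbits, the density of $m$, or the relative size of the exponents. Latt\`es maps are stochastic. So are the symmetric products of Collet-Eckmann rational maps whose Julia set is the sphere, since these rational maps have a mixing absolutely continuous invariant measure with positive exponent \cite{PRL}. They form a set of positive measure among rational maps \cite{Asp}.

We will use a condition which is weaker than stability.

\begin{definition}
The family $(f_\lambda)$ has persistent cycles at $\lambda_0$ if there are a neighborhood $M_0$ of $\lambda_0$ and a set $\cP$ of holomorphic maps $\gamma:M_0\to\PP^k$ such that:

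(1) for each $\gamma\in\cP$ there is $n\geq1$ such that, for all $\lambda\in M_0$, the point $\gamma(\lambda)$ is a non-critical fixed point of $f_\lambda^n$;

(2) the closure of $\{\gamma(\lambda_0):\gamma\in\cP\}$ contains $J_k(f_{\lambda_0})$.
\end{definition}

Repelling points are dense in $J_k$ by Briend-Duval \cite{BrD}. Hence a stable family has persistent cycles at every parameter.

\subsection{Main results}

\begin{theorem}\label{main}
Let $(f_\lambda)$ be a holomorphic family of endomorphisms of $\PP^k$, $k\geq1$, with persistent cycles at $\lambda_0$. Assume that $f=f_{\lambda_0}$ is stochastic and is not a Latt\`es map. Then for $\lambda$ near $\lambda_0$ there are automorphisms $h_\lambda$ of $\PP^k$, depending holomorphically on $\lambda$, such that $f_\lambda=h_\lambda\circ f\circ h_\lambda^{-1}$.
\end{theorem}

The exception is necessary, because of the flexible Latt\`es maps and their symmetric products. The parameter space may be an arbitrarily small disk.

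One might expect further exceptions when $k\geq2$, coming from maps which are of Latt\`es type only along the leaves of a foliation. The next result rules them out. Invariant foliations on surfaces were classified by Favre and Pereira \cite{FP}.

\begin{theorem}\label{fol}
If $J_k=\PP^k$, then $f$ preserves no singular holomorphic foliation of codimension $q$ with $0<q<k$.
\end{theorem}

\subsection{Some corollaries of the main results}

\begin{corollary}\label{stable}
If a stable family contains a stochastic map, then either all its members are conjugate by automorphisms of $\PP^k$, or all its members are Latt\`es maps.
\end{corollary}

\begin{corollary}\label{bif}
Every stochastic map belongs to the bifurcation locus of $\cH_d$.
\end{corollary}

\begin{corollary}\label{top}
Let $(f_\lambda)$ be a holomorphic family such that $f_{\lambda_0}$ is stochastic and not Latt\`es. Suppose that $f_\lambda=\phi_\lambda\circ f_{\lambda_0}\circ\phi_\lambda^{-1}$, where the $\phi_\lambda$ are homeomorphisms depending continuously on $\lambda$ and $\phi_{\lambda_0}=\mathrm{id}$. Then the conclusion of Theorem \ref{main} holds.
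\end{corollary}

\subsection{Outline of the paper}
Section 2 contains preliminaries, and Theorem \ref{fol} is proved in Section 3.

In Section 4 we construct inverse branches which are defined for all nearby parameters. They show that almost every point has a unique holomorphic continuation.

In Section 5 we prove Theorem \ref{main}. At $\lambda_0$ the images of the inverse branches fill a definite part of $\PP^k$, and at the other parameters they remain disjoint. Harnack's inequality then forces the Jacobian cocycles at different parameters to be cohomologous. This gives local holomorphic volume forms whose quotients are constant along the continuations. Let $q$ be the number of independent functions with this property. If $q=k$ the family is trivial, if $q=0$ the map is Latt\`es, and otherwise there is an invariant foliation. The passage from a measurable to a holomorphic object follows the idea of Liv\v sic \cite{Liv} and Shub-Sullivan \cite{SS}.

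The corollaries are proved in Section 6, and Section 7 discusses what is left open.

\section{Preliminaries}

We write $\Jac$ for the modulus of the complex Jacobian determinant in the Fubini-Study metric. Thus volumes are multiplied by $\Jac^2$. The letter $C$ denotes constants which do not depend on the number of iterates.

\subsection{The measure $\mu$ and the exceptional set}
We use the following known facts.

\medskip
(F1) The current $T$ has continuous local potentials, and quasi-plurisubharmonic functions are $\mu$-integrable. In particular $\mu$ gives no mass to pluripolar sets \cite{DS}.

\medskip
(F2) There is a proper algebraic subset $\cE$ with $f^{-1}(\cE)=\cE$ such that $d^{-kn}(f^n)^*\delta_y\to\mu$ for all $y\notin\cE$ \cite{DS}. Hence the forward images of any open set meeting $J_k$ cover $\PP^k\setminus\cE$.

\medskip
(F3) The Lyapunov exponents of $\mu$ are at least $\frac12\log d$ \cite{BrD}. They are all equal to $\frac12\log d$ if and only if $f$ is a Latt\`es map \cite{BeD}.

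\begin{lemma}\label{exc}
Assume that $J_k=\PP^k$.

(1) The set $\cE$ is empty or has codimension at least $2$.

(2) Let $W$ be a non-empty open set and let $y\notin\cE$. There are $n\geq0$, a connected open set $V\subset W$ and a neighborhood $V'$ of $y$ such that $f^n:V\to V'$ is a finite branched covering. Its critical values form a hypersurface $Z\subset V'$, possibly empty.
\end{lemma}

\begin{proof}
(1) Suppose that $\cE$ contains a hypersurface. After passing to an iterate, there is an irreducible hypersurface $\{h=0\}$ equal to its preimage. Then $h\circ F=ch^d$ for a homogeneous lift $F$ of $f$. The function $v=|h(z)|/\|z\|^{\deg h}$ satisfies $v\circ f\leq Cv^d$, so $\{v<\epsilon\}$ is forward invariant for small $\epsilon$. This contradicts (F2).

(2) By (F2), $y=f^n(x)$ for some $x\in W$, and $f^n$ is a finite map.
\end{proof}

\subsection{Graphs}
Consider a family with persistent cycles at $\lambda_0$. We take for $M$ a small ball centered at $\lambda_0=0$, with homogeneous lifts $F_\lambda$ defined near $\overline M$, and we write $f=f_0$. We will shrink $M$ finitely many times.

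Let $G_\lambda(z)=\lim d^{-n}\log\|F_\lambda^n(z)\|$. It is continuous in $(\lambda,z)$, and $G_\lambda-\log\|\cdot\|$ is bounded. For $z\neq0$, the contraction of $dz_0\wedge\dots\wedge dz_k$ with the vector $z$ defines a $k$-form $\Omega_z$ on the tangent space of $\PP^k$ at $[z]$. We define a continuous norm on $k$-forms by declaring that $|\Omega_z|_\lambda=1$ when $G_\lambda(z)=0$. By Euler's identity, every $k$-form $\Theta$ satisfies
\begin{equation}\label{norm}
|f_\lambda^*\Theta|_\lambda(x)=e^{j(\lambda,x)}\,|\Theta|_\lambda(f_\lambda(x)),
\end{equation}
where $j(\lambda,[z])=\log|d^{-1}\det DF_\lambda(z)|$ for $G_\lambda(z)=0$. The function $j$ is bounded above. The norm $|\cdot|_\lambda$ is comparable to the Fubini-Study norm, so
\begin{equation}\label{comp}
\sum_{i=0}^{n-1}j(\lambda,f_\lambda^i(x))=\log\Jac f_\lambda^n(x)+O(1),
\end{equation}
uniformly in $n$, $\lambda$ and $x$.

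For a holomorphic map $\gamma:M\to\PP^k$ put $\cF\gamma(\lambda)=f_\lambda(\gamma(\lambda))$. We may assume that $\cF(\cP)\subset\cP$. Let $\cJ$ be the closure of $\cP$ for locally uniform convergence. Its elements are called {\em graphs}, and we say that $\gamma$ passes through $\gamma(0)$. The following argument goes back to Ueda \cite{Ued}; see also \cite{BBD}.

\begin{lemma}\label{graphs}
The set $\cJ$ is compact and $\cF$-invariant, and a graph passes through every point of $J_k$. For $\gamma\in\cJ$, the function $j_\gamma(\lambda)=j(\lambda,\gamma(\lambda))$ is pluriharmonic or identically $-\infty$. On $\frac12M$ we have $|j_\gamma(\lambda)|\leq C(1+|j_\gamma(0)|)$.
\end{lemma}

\begin{proof}
Let $\gamma\in\cP$ have period $n$ and let $\Gamma$ be a holomorphic lift to $\CC^{k+1}\setminus\{0\}$. Then $F_\lambda^n(\Gamma)=a\Gamma$ with $a$ holomorphic and nowhere zero. Dividing $\Gamma$ by a $(d^n-1)$-th root of $a$, we get $F_\lambda^n(\Gamma)=\Gamma$. Hence $G_\lambda(\Gamma(\lambda))=0$.

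These lifts take values in a fixed compact subset of $\CC^{k+1}\setminus\{0\}$. By Montel's theorem $\cJ$ is compact, and every graph has a lift with $G_\lambda(\Gamma(\lambda))=0$. Compactness and Definition 1.2 (2) give a graph through each point of $J_k$. The function $\det DF_\lambda(\Gamma(\lambda))$ has no zero if $\gamma\in\cP$. By Hurwitz's theorem, for $\gamma\in\cJ$ it has no zero or vanishes identically. The estimate is Harnack's inequality.
\end{proof}

\subsection{Two lemmas from measure theory}
The first one is a variant of a criterion of Moore and Schmidt \cite{MS}. We write $S_n\psi=\sum_{i<n}\psi\circ f^i$.

\begin{lemma}\label{cob}
Let $m$ be an ergodic invariant probability measure and $\psi$ a measurable real function. Suppose that there are $A,\alpha>0$ and $N\geq1$ such that $m\{|S_n\psi|\leq A\}\geq\alpha$ for all multiples $n$ of $N$. Then $\psi=U\circ f-U$ almost everywhere, for some measurable real function $U$.
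\end{lemma}

\begin{proof}
The map $R(x,t)=(f(x),t+\psi(x))$ preserves $m\otimes dt$. Let $\chi$ be the indicator function of $\{|t|\leq A+1\}$. Then $\langle\chi\circ R^n,\chi\rangle\geq2\alpha$ when $N$ divides $n$, and these products are always non-negative. By the mean ergodic theorem there is a non-zero $R$-invariant function $H\in L^2(m\otimes dt)$.

The mass of the measure $|H(x,t)|^2dt$ is an $f$-invariant function of $x$, hence a positive constant. Let $U(x)$ be the smallest median of this measure. The invariance of $H$ gives $U(f(x))=U(x)+\psi(x)$.
\end{proof}

\begin{lemma}\label{osc}
Let $B$ be a ball. For infinitely many $n$, let $\cG_n$ be a finite set of injective holomorphic maps $g:B\to\PP^k$ with disjoint images. Assume that
\[
\sup_B\Jac g\leq C\inf_B\Jac g,\qquad \max_{g\in\cG_n}\diam g(B)\to0,\qquad\sum_{g\in\cG_n}\vol g(B)\geq\beta>0 .
\]
Let $V$ be a measurable map from $\PP^k$ to a separable metric space. Then there are $n_i\to\infty$ and $g_i\in\cG_{n_i}$ such that $\dist(V(g_i(y)),V(g_i(z)))\to0$ in measure on $B\times B$.
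\end{lemma}

\begin{proof}
Given $\epsilon>0$, Lusin's theorem gives a compact set $K$ with $\vol(\PP^k\setminus K)<\epsilon$ on which $V$ is uniformly continuous. For each $n$, some $g\in\cG_n$ satisfies $\vol(g(B)\setminus K)\leq(\epsilon/\beta)\vol g(B)$. Hence $\vol(B\setminus g^{-1}(K))\leq C\epsilon$. For large $n$ the set $V(K\cap g(B))$ has diameter less than $\epsilon$. Now let $\epsilon\to0$.
\end{proof}

\section{Invariant foliations}

In this section we prove Theorem \ref{fol}. A foliation of codimension $q$ is given by a non-zero twisted form $\eta\in H^0(\PP^k,\Omega^q(a))$ whose zero set has codimension at least $2$. Near a point where $\eta\neq0$ there are coordinates $(t,s)\in\CC^q\times\CC^{k-q}$ in which $\eta$ is a unit times $dt_1\wedge\dots\wedge dt_q$. We call such a chart a {\em flow box}. Note that $a>0$, because $\Omega^q(a)$ has no section for $a\leq0$.

\begin{proof}[Proof of Theorem \ref{fol}]
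Suppose that the foliation is invariant. Then $f^*\eta=P\eta$, where $P$ is a homogeneous polynomial of degree $e=a(d-1)>0$. Outside an algebraic set of codimension at least $2$, both $x$ and $f(x)$ lie in flow boxes. In these boxes $f$ has the form $(t,s)\mapsto(t'(t),s'(t,s))$, and $P$ is a unit times $\det(\partial t'/\partial t)$. So the divisor $D$ of $P$ is tangent to the foliation, and the same holds for its preimages. Hence the currents $S_n=e^{-1}d^{-n}(f^n)^*[D]$ satisfy $S_n\wedge\eta=0$.

\medskip
We claim that $S_n\to T$. Put $v=e^{-1}\log|P|-G_0$, where $G_0$ is the Green function of a lift of $f$. Then $S_n=T+dd^cv_n$ with $v_n=d^{-n}v\circ f^n$. We have $v_n\leq Cd^{-n}$, and by (F1)
\[
\int v_n\,d\mu=d^{-n}\int v\,d\mu\to0 .
\]
So no subsequence tends uniformly to $-\infty$, and $(v_n)$ is relatively compact in $L^1$. Every limit is non-positive. If a limit were not zero, Hartogs' lemma would give a ball and $\epsilon>0$ such that $v_n<-\epsilon$ on this ball along a subsequence. The ball has positive $\mu$-measure because $J_k=\PP^k$. This contradicts the last display and proves the claim.

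\medskip
It follows that $T\wedge\eta=0$. Let $u$ be a continuous potential of $T$ in a flow box. The equation says that each $\partial u/\partial s_i$ is holomorphic. Choose a holomorphic function $H$ with $\partial H/\partial s_i=\partial u/\partial s_i$ for all $i$. Then $u-2\,\mathrm{Re}\,H$ is a potential of $T$ which does not depend on $s$. Since $q<k$, we get $\mu=T^k=0$ in the box, a contradiction.
\end{proof}

\section{Inverse branches along the graphs}

From now on the family has persistent cycles at $0$, and $f=f_0$ is stochastic with measure $m$. The integral $\int\log\Jac f\,dm$ is the sum of the exponents, so $j(0,\cdot)\in L^1(m)$.

The construction below follows Briend-Duval \cite{BrD}. Versions with parameters appear in \cite{BBD} and in Bianchi-Rakhimov \cite{BR}.

\begin{proposition}\label{branches}
After shrinking $M$, there are concentric balls $B'\Subset B$ with center $x_0$, an integer $N$ and constants $\alpha,\kappa>0$ with the following property. For each positive multiple $n$ of $N$ there is a finite set $\cG_n$ of holomorphic maps $g:M\times B\to\PP^k$ such that, writing $g_\lambda=g(\lambda,\cdot)$:

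(1) $f_\lambda^n\circ g_\lambda=\mathrm{id}$, $\ \diam g_\lambda(B)\leq Ce^{-\kappa n}$, and $\sup_B\Jac g_\lambda\leq C\inf_B\Jac g_\lambda$.

(2) For each $\lambda$, the sets $g_\lambda(B)$, $g\in\cG_n$, are disjoint.

(3) The set $E_n=\bigcup_{g\in\cG_n}g_0(B')$ satisfies $m(E_n)\geq\alpha$.

(4) If $\gamma\in\cJ$ and $\gamma(0)\in g_0(B')$, then $\gamma(\lambda)=g_\lambda(\cF^n\gamma(\lambda))$ for all $\lambda\in M$.

Moreover, for large $n$, each set $g(M\times B)$ lies in a fixed compact subset of one of the standard affine charts.
\end{proposition}

\begin{proof}
The map $\gamma\mapsto\gamma(0)$ is a continuous semiconjugacy from the compact space $\cJ$ onto a set containing $J_k$. So $m$ lifts to an $\cF$-invariant probability measure $\nu$ on $\cJ$. The smallest exponent of $m$ is positive, so we can fix $N$ with $\int\log\|(Df^N)^{-1}\|\,dm<0$. For a ball $M_1\subset\frac12M$ centered at $0$, put
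\[
a(\gamma)=\sup_{\lambda\in M_1}\log\big\|Df_\lambda^N(\gamma(\lambda))^{-1}\big\| .
\]
This function is bounded below. Since $\|(Df_\lambda^N)^{-1}\|\leq C/\Jac f_\lambda^N$, Lemma \ref{graphs} gives
\[
a(\gamma)\leq C\Big(1+\sum_{i<N}|j(0,f^i(\gamma(0)))|\Big).
\]
The right side is $\nu$-integrable. By dominated convergence, $\int a\,d\nu<0$ when $M_1$ is small enough. We replace $M$ by such an $M_1$.

\medskip
Consider the natural extension of $(\cJ,\cF^N,\nu)$. Its points are sequences $(\gamma_{-i})_{i\geq0}$ with $\cF^N\gamma_{-i-1}=\gamma_{-i}$. Put $a_i=a(\gamma_{-i})$. By Birkhoff's theorem there are $\tau,C>0$ and a set $\mathcal A$ of positive measure on which
\begin{equation}\label{pesin}
a_1+\dots+a_i\leq C-3\tau i,\qquad a_i\leq C+\tau i/4\qquad(i\geq1).
\end{equation}

The maps $f_\lambda^N$ are bounded in $C^2$. So the inverse function theorem gives $c>0$ with the following property. If $\|Df^N_\lambda(z)^{-1}\|\leq e^t$, then $f_\lambda^N$ has an inverse branch on the ball of center $f_\lambda^N(z)$ and radius $ce^{-2t}$, which sends the center to $z$ and has derivative at most $e^{t+\tau}$.

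Choose $\rho>0$ such that $\rho e^{C-2\tau i}\leq ce^{-2C-\tau(i+1)/2}$ for all $i\geq0$. By \eqref{pesin} and induction on $i$, for every sequence in $\mathcal A$ and every $\lambda\in M$, the inverse branch of $f_\lambda^{Ni}$ sending $\gamma_0(\lambda)$ to $\gamma_{-i}(\lambda)$ is defined on $B(\gamma_0(\lambda),\rho)$. Its derivative is at most $e^{C-2\tau i}$. It depends holomorphically on $\lambda$ by the implicit function theorem.

The logarithm of the Jacobian of the $i$-th one-step branch is Lipschitz with constant $Ce^{2a_i}\leq C'e^{\tau i/2}$. It is evaluated on a set of diameter $O(e^{-2\tau i})$. Summing over $i$ gives a uniform bound for the distortion of the Jacobian.

\medskip
We may take $\rho$ so small that every ball of radius $2\rho$ lies in a fixed compact subset of a standard affine chart. Choose $x_0$ such that the sequences in $\mathcal A$ with $\gamma_0(0)\in B(x_0,\rho/8)$ have measure $\alpha>0$. Put $B=B(x_0,\rho/2)$ and $B'=B(x_0,\rho/4)$. By compactness of $\cJ$, we can shrink $M$ so that
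\begin{equation}\label{move}
\dist(\gamma(\lambda),\gamma(0))<\rho/8\qquad(\gamma\in\cJ,\ \lambda\in M).
\end{equation}
Let $\cG_{Ni}$ consist of the restrictions to $M\times B$ of the branches given by the selected sequences. Then (1) and the last assertion hold. Item (3) holds because $\gamma_{-i}(0)$ has law $m$.

Two inverse branches of $(\lambda,x)\mapsto(\lambda,f_\lambda^n(x))$ whose images meet agree on an open set, so they are equal. This gives (2) and the finiteness of $\cG_n$. In (4), the graph $\cF^n\gamma$ stays in $B$ by \eqref{move}. Both sides of the identity are lifts of $\cF^n\gamma$, and they agree at $\lambda=0$, where $f^n$ is locally invertible. So they agree near $0$, hence on $M$.
\end{proof}

\begin{lemma}\label{full}
We have $J_k=\PP^k$, and $m$ is equivalent to $\vol$.
\end{lemma}

\begin{proof}
Let $S$ be the set where the density of $m$ is positive. Up to null sets, $f(S)\subset S$ and $S\subset J_k$. For $\delta>0$, let $\cG_n'$ be the set of $g\in\cG_n$ with $\vol(S\cap g_0(B))\geq\delta\vol g_0(B)$. The images of the other branches meet $S$ in a set of volume at most $\delta\vol(\PP^k)$. Since $m\ll\vol$, for small $\delta$ the images of the branches in $\cG_n'$ have total $m$-measure at least $\alpha/2$. Their total volume is therefore bounded below.

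Apply Lemma \ref{osc} to these maps $g_0$ and to the indicator function of $S$. The sets $g_0^{-1}(S)$ have volume bounded below. So along the resulting sequence their volume tends to $\vol(B)$. They are contained in $S$ up to null sets, hence so is $B$. In particular $B\subset J_k$, and (F2) concludes the proof.
\end{proof}

In the sequel, ``almost every'' refers to $\vol$.

\begin{lemma}\label{unique}
Through almost every point $y$ passes exactly one graph $\gamma_y$. It depends measurably on $y$, and $\cF\gamma_y=\gamma_{f(y)}$ almost everywhere.
\end{lemma}

\begin{proof}
Let $Y$ be the set of points through which exactly one graph passes. By compactness of $\cJ$, it is a Borel set on which $y\mapsto\gamma_y$ is continuous. If $y\in E_n$, any two graphs through $y$ are at distance at most $Ce^{-\kappa n}$, by Proposition \ref{branches} (1) and (4). So $Y$ contains $\limsup E_n$, and $m(Y)\geq\alpha$.

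If $y$ is not critical and $f(y)\in Y$, then $y\in Y$, by uniqueness of lifts. Hence $m(Y)=1$ by ergodicity. The last assertion follows from uniqueness.
\end{proof}

\section{Rigidity}

In this section we prove Theorem \ref{main}.

\subsection{Comparison of the Jacobians}
Put
\[
\psi_\lambda(y)=j(\lambda,\gamma_y(\lambda))-j(0,y).
\]
By Lemmas \ref{graphs} and \ref{unique}, for almost every $y$ the function $\lambda\mapsto S_n\psi_\lambda(y)$ is pluriharmonic and vanishes at $0$.

\begin{proposition}\label{U}
After shrinking $M$, for every $\lambda\in M$ there is a measurable function $U_\lambda$ such that $\psi_\lambda=U_\lambda\circ f-U_\lambda$ almost everywhere.
\end{proposition}

\begin{proof}
Let $g\in\cG_n$. By \eqref{comp} and Proposition \ref{branches} (1) and (4), for almost every $y\in g_0(B')$ we have
\[
S_n\psi_\lambda(y)=\log\Jac g_0(x_0)-\log\Jac g_\lambda(x_0)+O(1).
\]
Hence
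\[
\int_{g_0(B')}e^{-2S_n\psi_\lambda}\,d\!\vol\leq C\big(\Jac g_\lambda(x_0)\big)^2\leq C'\vol g_\lambda(B).
\]
The sets $g_\lambda(B)$ are disjoint. Summing over $g$, we get $\int_{E_n}e^{-2S_n\psi_\lambda}\,d\!\vol\leq C$ for all $\lambda\in M$.

The integrand is plurisubharmonic in $\lambda$. We integrate over $M$ and use the sub-mean value inequality:
\[
\int_{E_n}\ \sup_{\lambda\in\frac12M}e^{-2S_n\psi_\lambda}\,d\!\vol\leq C .
\]
Recall that $m\ll\vol$ and $m(E_n)\geq\alpha$. By Chebyshev's inequality there is $A>0$, independent of $n$, such that the points $y$ satisfying $S_n\psi_\lambda(y)\geq-A$ for all $\lambda\in\frac12M$ have $m$-measure at least $\alpha/2$. For these points, Harnack's inequality gives $|S_n\psi_\lambda(y)|\leq CA$ on $\frac14M$. Now apply Lemma \ref{cob}.
\end{proof}

\subsection{Adapted volume forms}
By a {\em volume form} we mean a nowhere vanishing holomorphic $k$-form on an open subset of $\PP^k$, depending holomorphically on $\lambda$. Its pull-back is taken by $f_\lambda$ for each $\lambda$. Fix a countable dense set $Q\subset M$. For a volume form $\Theta$ and $\lambda\in Q$, put
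\[
e_\Theta(\lambda,y)=\log|\Theta|_\lambda(\gamma_y(\lambda))-\log|\Theta|_0(y)+U_\lambda(y).
\]
By \eqref{norm} and Proposition \ref{U}, outside the critical set we have, almost everywhere,
\begin{equation}\label{inv}
e_{f^*\Theta}(\lambda,y)=e_\Theta(\lambda,f(y)).
\end{equation}

\begin{proposition}\label{form}
There is a volume form $\Theta$ on $M\times B$ such that, for each $\lambda\in Q$, the function $e_\Theta(\lambda,\cdot)$ is almost everywhere constant on $B'$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{osc} to the maps $g_0$, $g\in\cG_n$, and to $V=(U_\lambda)_{\lambda\in Q}$, with values in the separable metrizable space $\mathbb R^Q$. We obtain branches $g^i\in\cG_{n_i}$ such that, for each $\lambda\in Q$,
\begin{equation}\label{small}
U_\lambda(g_0^i(y))-U_\lambda(g_0^i(z))\to0\quad\text{in measure on }B\times B.
\end{equation}
We may assume that their images lie in one compact subset of one affine chart. Let $\sigma$ be the standard volume form of this chart. Put $\Theta^i=c_i(\lambda)(g_\lambda^i)^*\sigma$, where $c_i$ is the nowhere vanishing holomorphic function for which $\Theta^i(\lambda,x_0)$ equals a fixed non-zero form. By the distortion bound, the $\Theta^i$ are uniformly bounded above and below. A subsequence converges locally uniformly to a volume form $\Theta$.

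Let $y\in B'$ and $y_i=g_0^i(y)$. By \eqref{inv}, for almost every $y$,
\[
e_{\Theta^i}(\lambda,y)=\log\Big|\frac{c_i(\lambda)}{c_i(0)}\Big|+\log|\sigma|_\lambda(\gamma_{y_i}(\lambda))-\log|\sigma|_0(y_i)+U_\lambda(y_i).
\]
The first term does not depend on $y$. The points $\gamma_{y_i}(\lambda)$ and $y_i$ lie in $g_\lambda^i(B)$ and $g_0^i(B)$, whose diameters tend to $0$. So the oscillations of the second and third terms tend to $0$. Together with \eqref{small}, this shows that $e_\Theta(\lambda,y)=e_\Theta(\lambda,z)$ for almost every $(y,z)\in B'\times B'$.
\end{proof}

We subtract a constant from each $U_\lambda$ so that $e_\Theta=0$ on $B'$. The graphs are equicontinuous, so the following definition makes sense.

\begin{definition}
A germ of volume form $\Theta'$ at $(0,x)$ is adapted if $e_{\Theta'}(\lambda,y)=0$ for all $\lambda\in Q$ near $0$ and almost every $y$ near $x$. A germ of holomorphic function $\Phi$ at $(0,x)$ is a first integral if
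\[
\Phi(\lambda,\gamma_y(\lambda))=\Phi(0,y)
\]
for all $\lambda$ near $0$ and almost every $y$ near $x$.
\end{definition}

Both properties pass to nearby base points. If $x$ is not critical, pull-back gives bijections between the adapted germs at $f(x)$ and at $x$, and between the first integrals at $f(x)$ and at $x$.

\begin{lemma}\label{ratio}
The quotient of two adapted germs is a first integral.
\end{lemma}

\begin{proof}
Let $\Phi$ be the quotient. For almost every $y$ near $x$, the holomorphic function $\lambda\mapsto\Phi(\lambda,\gamma_y(\lambda))$ has modulus $|\Phi(0,y)|$ on a dense subset of a neighborhood of $0$. So it is constant.
\end{proof}

\subsection{End of the proof}
For $x\in\PP^k$, let $\mathcal N_x$ be the subspace of the cotangent space spanned by the differentials at $x$ of the functions $\Phi(0,\cdot)$, where $\Phi$ is a first integral at $(0,x)$. Let $q$ be the maximum of $\dim\mathcal N_x$, and let $W$ be the set where it is attained.

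Near a point of $W$ there are $q$ first integrals with independent differentials, and by maximality they span $\mathcal N$. So $W$ is open, and $\mathcal N$ is an integrable holomorphic subbundle over $W$. If $x$ is not critical, then $\mathcal N_x=f^*\mathcal N_{f(x)}$. In the notation of Lemma \ref{exc} (2), it follows that $V'\setminus Z\subset W$. Thus, outside $\cE$, the complement of $W$ is locally contained in a hypersurface. In particular $W$ is connected and dense.

We treat the possible values of $q$ separately.

\begin{lemma}\label{middle}
We have $q=0$ or $q=k$.
\end{lemma}

\begin{proof}
Suppose that $0<q<k$. In affine coordinates, the quotients of the Pl\"ucker coordinates of $\mathcal N$ are meromorphic functions on $W$. Let $\theta$ be one of them, and let $f^n:V\to V'$ be as in Lemma \ref{exc} (2). By invariance, $\theta\circ f^n$ is a rational expression in the Pl\"ucker coordinates of $\mathcal N|_V$ and the entries of $Df^n$. So it extends meromorphically to $V$.

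On $V'\setminus Z$, the function $\theta$ is the average of $\theta\circ f^n$ over the fibers of the covering. Hence it extends meromorphically to $V'$. By Lemma \ref{exc} (1) and Levi's theorem it extends across $\cE$, so it is rational. Therefore $\mathcal N$ is the conormal bundle of an invariant algebraic foliation. This contradicts Lemma \ref{full} and Theorem \ref{fol}.
\end{proof}

\begin{lemma}\label{trivial}
If $q=k$, then for $\lambda$ near $0$ there are automorphisms $h_\lambda$, depending holomorphically on $\lambda$, with $h_\lambda\circ f=f_\lambda\circ h_\lambda$.
\end{lemma}

\begin{proof}
Let $x\in W$, and let $\Phi=(\Phi_1,\dots,\Phi_k)$ be first integrals with independent differentials at $x$. For almost every $y$ near $x$ and for $\lambda$ near $0$,
\[
\gamma_y(\lambda)=\Phi(\lambda,\cdot)^{-1}\big(\Phi(0,y)\big).
\]
So, in a chart, the Taylor coefficients of $\gamma_y$ at $\lambda=0$ agree almost everywhere near $x$ with holomorphic functions of $y$. By \eqref{move}, they satisfy Cauchy's estimates on a polydisk $M'\subset M$ which does not depend on $x$. Hence there is a holomorphic map $h:M'\times W\to\PP^k$ such that $h(\cdot,y)=\gamma_y$ for almost every $y$.

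By \eqref{move} again, $\dist(h(\lambda,y),y)\leq\rho/8$. Riemann's theorem extends $h$ first to $M'\times(\PP^k\setminus\cE)$ and then to $M'\times\PP^k$. Each $h_\lambda=h(\lambda,\cdot)$ is a holomorphic self-map of $\PP^k$ homotopic to $h_0=\mathrm{id}$, so it is an automorphism. Lemma \ref{unique} gives the conjugacy relation.
\end{proof}

\begin{lemma}\label{lattes}
If $q=0$, then $f$ is a Latt\`es map.
\end{lemma}

\begin{proof}
In this case every first integral is constant on $\{\lambda=0\}$. By Lemma \ref{ratio}, the functions $\log|\Theta'|_0^2$ attached to the adapted germs $\Theta'$ at a given point differ by constants. We first glue them into a single function.

Let $y\notin\cE$, and take $f^n:V\to V'$ as in Lemma \ref{exc} (2), with $V\subset B'$. Each local inverse branch $g$ of this covering over $V'\setminus Z$ extends to nearby parameters, and $g^*\Theta$ is adapted. Put
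\[
w_{V'}=\log\sum_g|g^*\Theta|_0^2\qquad\text{on }V'\setminus Z,
\]
the sum being over all the sheets. Locally this function differs by a constant from $\log|\Theta'|_0^2$, for any adapted germ $\Theta'$.

A hypersurface does not disconnect an open set. So the difference of two functions $w_{V'}$ extends to a locally constant function on the intersection of their domains $V'$. By Lemma \ref{exc} (1), $\PP^k\setminus\cE$ is simply connected. After adding constants, the $w_{V'}$ therefore glue to a continuous function $w$. It is defined outside a closed set which is contained in a countable union of local analytic sets of positive codimension.

By \eqref{norm}, the function $2j(0,\cdot)+w\circ f-w$ is locally constant outside a closed set of the same kind. The complement of such a set is connected, and it has full measure for $m$ and for $\mu$. Hence there is a constant $c$ such that
\[
2j(0,\cdot)=c+w-w\circ f
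\]
almost everywhere for both measures. An integrable function which is a measurable coboundary has integral zero, by Birkhoff's theorem and Poincar\'e recurrence. By \eqref{comp}, the sums of the Lyapunov exponents of $m$ and of $\mu$ are both equal to $c/2$.

Now $\frac1n\log\Jac f^n\to c/2$ at $\vol$-almost every point, while
\[
\int(\Jac f^n)^2\,d\!\vol=d^{kn}\vol(\PP^k).
\]
So $c\leq k\log d$. By (F3), all the exponents of $\mu$ are equal to $\frac12\log d$, and $f$ is a Latt\`es map.
\end{proof}

Lemmas \ref{middle}, \ref{trivial} and \ref{lattes} prove Theorem \ref{main}. \qed

\section{Some corollaries of the main results}

\subsection{Stable families}
\begin{proof}[Proof of Corollary \ref{stable}]
Let $f=f_{\lambda_0}$ be stochastic. If $f$ is a Latt\`es map, then by (F3) the pluriharmonic function $L$ attains its minimum $\frac k2\log d$ at $\lambda_0$. So $L$ is constant, and all members of the family are Latt\`es maps.

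Otherwise, by Theorem \ref{main}, $f_\lambda$ is conjugate to $f$ for $\lambda$ near $\lambda_0$. Conjugacy classes are closed algebraic subsets of $\cH_d$, by Levy \cite{Lev}. The parameters for which $f_\lambda$ is conjugate to $f$ thus form an analytic subset of $M$ with non-empty interior. It is all of $M$.
\end{proof}

\subsection{The bifurcation locus}
\begin{proof}[Proof of Corollary \ref{bif}]
Suppose that a stochastic map has a stable connected neighborhood in $\cH_d$. This neighborhood is not contained in one conjugacy class, because
\[
\dim\cH_d=(k+1)\binom{k+d}{k}-1>(k+1)^2-1 .
\]
By Corollary \ref{stable} it consists of Latt\`es maps, which are post-critically finite. But no open subset of $\cH_d$ consists of post-critically finite maps. This is classical for $k=1$, and it follows from \cite{GTV} for $k\geq2$.
\end{proof}

\subsection{Topologically trivial deformations}
\begin{proof}[Proof of Corollary \ref{top}]
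Let $p\in J_k$ be a repelling point of period $n$ for $f_{\lambda_0}$, and put $\gamma(\lambda)=\phi_\lambda(p)$. This is a continuous section of the analytic set $\{(\lambda,x):f_\lambda^n(x)=x\}$, which is a finite branched covering of $M$. So $\gamma$ is holomorphic outside the branch locus, and then everywhere by Riemann's theorem.

A point is critical exactly when the map is not injective in any neighborhood of it. This property is preserved by $\phi_\lambda$, so $\gamma(\lambda)$ is never critical for $f_\lambda^n$. The points $p$ are dense in $J_k$. Hence the family has persistent cycles at $\lambda_0$, and Theorem \ref{main} applies.
\end{proof}

\section{Further discussion}

In dimension one, rigidity is known under a weaker hypothesis: it suffices that the conical points have positive area \cite{Hai}. Our proof does not reach this generality. It uses the finiteness of $m$ twice. In Proposition \ref{branches}, integrability and Harnack's inequality carry the expansion to nearby parameters. In Proposition \ref{U}, a definite proportion of the mass is covered by good inverse branches of the same length. It would be interesting to treat infinite invariant measures.

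\medskip
One may also ask whether a non-trivial stable family can contain a map with $J_k=\PP^k$ which is not Latt\`es. For $k=1$ this amounts to the problem of invariant line fields for maps with empty Fatou set. Theorem \ref{main} shows that such a map cannot be stochastic, and Theorem \ref{fol} shows that it cannot preserve a foliation. We do not know the answer in general.

\end{document}
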